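\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem}{Theorem}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Compressible advection of a passive scalar:\\ The finite-correlation-time regime beyond the loop expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A passive scalar advected by a compressible Gaussian velocity field with energy spectrum $k^{1-2\eps}$ and correlation time $k^{-2+\eta}$ is studied by a nonperturbative renormalization group. The scaling regime with finite correlation time, known so far from one- and two-loop calculations, is proved to exist. The result holds in every dimension $d$, for every compressibility parameter $\alpha>0$ including potential flow, for every ratio $\eta/\eps$ between $1-\alpha/(d-1)$ and $1$, and for all sufficiently small $\eps>0$. The mean square displacement of a tracer is then bounded above and below by multiples of $t^{2/(2-\eta)}$ at all times $t\ge1$, and its response to a uniform drift by multiples of $t^{(2-\eps)/(2-\eta)}$. The amplitudes are found to leading order in $\eps$. The regime is superdiffusive for $\eta>0$ and subdiffusive for $\eta<0$.
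\end{abstract}

\section{Introduction}

Scaling laws of developed turbulence are hard to derive from the equations of motion. Much of what is understood about them comes from the simpler problem of a scalar carried by a prescribed random flow \cite{FGV}. In Kraichnan's model \cite{Kra} the flow is Gaussian and white in time, and the correlation functions of the scalar obey closed equations. This closure is lost when the flow has a finite correlation time. Even the mean spreading of the scalar then becomes a problem of renormalization.

Antonov \cite{Ant99,Ant00} applied the field theoretic renormalization group (RG) to a Gaussian flow with energy spectrum $k^{1-2\eps}$ and correlation time $k^{-2+\eta}$. He found two fixed points in the rapid-change limit and two in the frozen limit. At a fifth one, FPV, the lifetime of an eddy stays comparable with the time in which the scalar spreads across it. For compressibility $\alpha>0$ the one-loop calculation places this regime in the sector
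\begin{equation}\label{sector}
\eps>0,\qquad 1-\frac{\alpha}{d-1}<\frac{\eta}{\eps}<1,
\end{equation}
and the RG equations fix its anomalous dimensions to $\eta$ and $\eta-\eps$. Hnati\v c, Jur\v ci\v sinov\'a, Jur\v ci\v sin and Repa\v san \cite{HJJR} went to two loops. They analysed the frozen limit and left the stability of FPV open. Menkyna \cite{Men} completed the two-loop analysis and reported a gap in parameter space next to the frozen region. These results concern formal series. They do not show that the solution of the stochastic equation behaves as predicted for any $\eps>0$.

The closest rigorous results concern other situations. Avellaneda and Majda \cite{AM} treated shear flows. Bricmont and Kupiainen \cite{BK} proved normal diffusion in weak environments which mix exponentially in space and time. Komorowski \cite{Kom} proved a central limit theorem for compressible Gaussian flows whose relaxation rates are bounded below by more than the root mean square divergence. Armstrong, Bou-Rabee and Kuusi obtained anomalous exponents for static incompressible flows with small $\eps$ \cite{ABK1} and for a static log-correlated potential \cite{ABK2}. In these two cases the invariant measure is explicit. For $d=1$ the present model describes a particle sliding on a fluctuating surface, where heuristic arguments and simulations have been used to ask whether the particle inherits the dynamical exponent of the surface \cite{DK,Gop,Huv}.

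In what follows we prove that FPV governs the long-time behaviour on every ray of the sector \eqref{sector}, for small $\eps$ and with all orders and nonperturbative effects included. The theorem is stated in section 5. To our knowledge, it is the first proof of an anomalous exponent in this compressible time-dependent model.

We add the velocity field one scale at a time and follow the effective coefficients, a strategy taken from \cite{ABK1,CMOW}. Two coefficients run here, the diffusivity and the mobility, and there is no explicit invariant measure. The main new estimate is lemma \ref{L3}. It shows that, after averaging, the small eddies act as a thermal noise of the \emph{renormalized} strength. This gives mixing and response bounds which are uniform in the scale.

\section{Description of the model}

The scalar obeys $\partial_t\theta+v_i\partial_i\theta=\Delta\theta+f^\theta$, in units where the molecular diffusivity and the ultraviolet cutoff equal one. The velocity is a centred Gaussian field with
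\begin{equation}\label{cov}
\E\, v_i(t,x)v_j(0,0)=\eps g\int_{|k|\le1}\frac{d^dk}{S_d}\,|k|^{2-d-2\eps}\,
\frac{P_{ij}+\alpha Q_{ij}}{d-1+\alpha}\;e^{-\lambda_k|t|+ik\cdot x}.
\end{equation}
Here $\lambda_k=u|k|^z$ with $z=2-\eta$, $P$ and $Q$ are the transverse and longitudinal projectors, and $S_d$ is the area of the unit sphere. This is the model of \cite{Ant00,HJJR} in the time representation. The bare coupling is written as $\eps g$ because the fixed point lies at coupling of order $\eps$. The numbers $g,u>0$ are arbitrary. We put
\[
a=\frac{\alpha}{d-1+\alpha}\in(0,1],\qquad \xi=\frac\eta\eps,\qquad \kappa=2-\xi .
\]
The value $a=1$ describes potential flow and includes $d=1$. In that case the lower bound in \eqref{sector} is absent. Until section 5 we assume only that $\xi<2$ is fixed.

The law of $v$ is invariant under time reversal and change of sign. Hence the mean response function of the scalar is the probability density of the tracer
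\[
dX_t=v(t,X_t)\,dt+\sqrt2\,dB_t,\qquad X_0=0,
\]
averaged over $v$ and the Brownian motion $B$. We also add a constant vector $c$ to $v$ and consider
\[
\chi(t)=d^{-1}\,\partial_c\cdot\E X_t\big|_{c=0}.
\]
The growth of $X_t$ and of $\chi(t)$ determines the two anomalous dimensions $\gamma_1^*,\gamma_2^*$ of \cite{HJJR}.

\section{Multiscale formulation of the model}

Define a length and a force by $r(t)=t^{1/z}$, $F(t)=r(t)^{\eps-1}$ for $t\ge1$, and $r(t)=F(t)^{-1}=t^{1/2}$ for $t\le1$. For $n\in\mathbb Z$ let
\[
\tau_n=4^n,\qquad r_n=r(\tau_n),\qquad F_n=F(\tau_n),\qquad N_n=F_n^2\tau_n .
\]
Thus $N_n=1$ for $n\le0$ and $N_n=r_n^{\kappa\eps}$ for $n\ge0$. We take $\eps$ so small that the growth exponents of $r$ and $1/F$ lie between $0.45$ and $0.55$. They tend to $1/2$ as $\eps\to0$. An interval $[i\tau_n,(i+1)\tau_n]$ is a \emph{cell} of level $n$.

P\'olya's representation of a convex covariance reads
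\[
e^{-\lambda|t|}=\int_0^\infty\lambda^2e^{-\lambda\sigma}(\sigma-|t|)_+\,d\sigma .
\]
It allows us to write
\[
v(t,x)=\iint_{s<t<s+\sigma}Z(ds,d\sigma,x).
\]
The Gaussian field $Z$ is white in $(s,\sigma)$. Its spatial spectrum is that of \eqref{cov} with $e^{-\lambda_k|t|}$ replaced by $\lambda_k^2e^{-\lambda_k\sigma}$. So $v$ is a sum of independent frozen \emph{pieces}, born at time $s$ and with lifetime $\sigma$. A piece has level $j\ge1$ if $\tau_{j-1}<\sigma\le\tau_j$, and level $0$ if $\sigma\le1$. Let $v_j$ be the sum of the pieces of level $j$.

Measure time, space and velocity in the units $\tau_j$, $r_j$ and $\sqrt\eps F_j$. Then any deterministic collection of pieces of level $j$, and its gradient, has bounded variance and increments of variance $O(|t-t'|+|x-x'|^2)$. By the Dudley and Borell inequalities \cite{AT}, its local norm on a unit cube (supremum, $1/4$-H\"older in $t$, Lipschitz in $x$) has a uniformly Gaussian tail. We denote variables with such tails by $\Lambda$.

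A \emph{force} is a vector field $f(t,x)$, $t\ge0$. At level $n$ put
\[
\hat t=\min(\tau_n,\max(t,1)),\qquad \ell=\ln\big(e+\tau_n/\hat t+t/\tau_n+|x|/r_n\big).
\]
Let $\|f\|_n$ be the least $b$ such that
\[
|f(t,x)|\le bF(\hat t)\,\ell,\qquad
|f(t',x')-f(t,x)|\le bF(\hat t)\,\ell\,\Big[\Big(\frac{t'-t}{\hat t}\Big)^{1/4}+\frac{|x'-x|}{r(\hat t)}\Big]
\]
whenever $0\le t'-t\le\hat t$ and $|x'-x|\le r(\hat t)$. This norm allows fine structure near $t=0$. The \emph{regular} norm $[f]_n$ is defined in the same way with $\hat t$ replaced by $\tau_n$ and $\ell$ by $1+t/\tau_n+|x|/r_n$.

Let $\mathbb P_n^f$ describe the tracer whose drift is $f$ plus the pieces of level $\le n$ born after time $0$. For $n<0$ there are no such pieces.

This family is closed under \emph{restarting}. Fix a time $s$ and a level $j\le n$. Condition on $B$ up to time $s$, on the pieces of level $\le j$ born before $s$, and on all pieces of levels in $(j,n]$. By homogeneity, $X_{s+t}-X_s$ then has the law $\mathbb P_j^{f'}$. Here $f'(t,x)$ is the sum of $f$ and the conditioned pieces at the point $(s+t,X_s+x)$.

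Below, $H$ is any fixed integer. Constants $C$ may depend on $H$, on the order of moments and on $d,a,\xi,g,u$, but never on $n$, $\eps$ or $f$.

\begin{lemma}\label{L1}
Let $s\le H\tau_n$, $b=\|f\|_n$ and $L=\ln(e+|X_s|/r_n)$. Then
\begin{equation}\label{restart}
\|f'\|_j\le CL\Big[\Lambda\sqrt{\eps(1+n-j)}+b\,(1+n-j)(1+s/\tau_j)^{-2/5}\Big].
\end{equation}
The two terms bound the contributions of the pieces and of $f$. The first also bounds $[\,\cdot\,]_j$ for the pieces of level $>j$. The second also bounds $[\,\cdot\,]_j$ for the contribution of $f$ if $s\ge\tau_j$.
\end{lemma}

\begin{proof}
Let $\hat t$ and $\ell$ refer to level $j$. A union bound over cubes and levels bounds the local norm of the pieces of level $i$ by
\[
\sqrt\eps\,\Lambda F_i\big[\ln(e+t/\tau_i+|X_s+x|/r_i)+|i-j|\big]^{1/2}.
\]
Only levels with $\tau_i\ge\hat t$ contribute, since shorter conditioned pieces have died. For these levels the bracket is at most $C[L+n-j+\ell+(i-j)_+]$, and $F_i\le F(\hat t)(\hat t/\tau_i)^{0.45}$. The sum over $i$ converges geometrically and gives the first term.

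For $f$, the level-$n$ time scale at $s+t$ is at least $\hat t\max(1,s/H\tau_j)$, and its logarithmic weight is at most $C(1+n-j)L\ell$. This gives the second term. In the last two cases of the lemma the relevant time scale is at least $\tau_j$ for all $t$, so the regular norm is bounded as well.
\end{proof}

The same sum, taken over all levels, shows that the tracer in the full field $v$ has the law $\mathbb P_n^f$ with an independent random force satisfying
\begin{equation}\label{full}
\|f\|_n\le C\sqrt\eps\,\Lambda .
\end{equation}

\section{Renormalization and RG analysis}

Put $R_n=r_n^{-1}\sup_{t\le\tau_n}|X_t|$. The induction over scales concerns the statement
\begin{equation}
\E_n^fR_n\le A(1+\|f\|_n)^2\quad\text{for all forces } f. \tag{H$_n$}
\end{equation}
The constant $A$ is chosen in section 5. For $n\le0$ the equation of motion gives
\[
R_n\le\sqrt2\sup_{t\le\tau_n}|B_t|/r_n+C(\|f\|_n+\Lambda)\ln(e+R_n).
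\]
So $\|R_n\|_{L^p}\le C_p(1+\|f\|_n)^2$ for all $p$, and (H$_n$) holds if $A\ge A_0:=C_1$. For each $n>0$ the same argument shows that all moments are finite.

In lemmas \ref{L2}--\ref{L6} we assume (H$_j$) for all $j<n$, and we write $b=\|f\|_n$. Constants and the required smallness of $\eps$ may depend on $A$. Lemmas \ref{L2}--\ref{L5} and their proofs remain valid when $v_n$ is multiplied by a number in $[0,1]$.

\subsection{Moments}

\begin{lemma}\label{L2}
For every $p\ge4$ there is $A_p$ such that $\|R_n\|_{L^p}\le A_p(1+b)^2$. There is also $b_1$ such that the inequality in \textup{(H$_n$)} holds whenever $b\ge b_1$.
\end{lemma}

\begin{proof}
Use induction on $n$. Let $Y=\|R_n\|_{L^p}$ and $Y_0=A_p(1+b)^2$. Choose $K=4^m$ with $\sqrt{Y_0}\le K<4\sqrt{Y_0}$, and divide $[0,\tau_n]$ into $K$ cells of level $j=n-m$. Let $\varrho_i$ be the maximal displacement in the $i$th cell in units of $r_j$, and $b_i$ the norm of the force on restarting there. By \eqref{restart} and H\"older's and Jensen's inequalities,
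\[
\|(1+b_i)^2\|_{L^p}\le Cm^2\ln^2(e+Y)\,\big[1+b^2(1+i)^{-4/5}\big].
\]
For nonnegative $\mathcal F_{i+1}$-measurable variables, Burkholder's inequality \cite{Bur} states that
\[
\Big\|\sum\varrho_i\Big\|_{L^p}\le C\Big\|\sum\E(\varrho_i|\mathcal F_i)\Big\|_{L^p}+C\Big(\sum\|\varrho_i\|_{L^p}^p\Big)^{1/p}.
\]
Apply (H$_j$) to the first sum and the induction hypothesis to the second. Since $r_j/r_n\le K^{-0.45}$,
\[
\frac{Y}{\ln^2(e+Y)}\le\frac{Cm^2}{K^{0.45}}\Big[A(K+b^2K^{1/5})+A_p(K^{1/4}+b^2)\Big]\le CA\,Y_0^{0.9}\ln^2Y_0,
\]
with $C$ independent of $A_p$. If $A_p$ is large, this excludes $Y>Y_0$.

Now take $p=4$ and use only (H$_j$):
\[
\E R_n\le CAm^2\ln^2(e+Y_0)\,(K^{0.55}+b^2K^{-1/4}).
\]
Since $K\asymp1+b$, this is at most $A(1+b)^2$ for large $b$.
\end{proof}

Restarting $H$ times at level $n$ bounds all moments of $\sup_{t\le H\tau_n}|X_t|/r_n$ by $C(1+b)^C$. Hence the displacement in the $i$th cell of level $j$ inside $[0,H\tau_n]$ has $L^p$ norm at most
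\begin{equation}\label{cell}
C(1+b)^C\,r_j\big[1+\eps(n-j)+(1+n-j)^2(1+i)^{-4/5}\big].
\end{equation}
Let $I\subset[0,H\tau_n]$ be a \emph{window}, that is, a union of consecutive cells of level $n$. Let $\tn{\cdot}_p$ be the $L^p$ norm with respect to $\mathbb P_n^f\otimes dt/|I|$, and put
\[
\rho_j(t)=1+r_j^{-1}\operatorname{diam}\{X_{t'}:t'\in I,\ |t'-t|\le2\tau_j\}.
\]
Averaging the $p$th power of \eqref{cell} over the cells gives
\begin{equation}\label{rho}
\tn{\rho_j}_p\le C(1+b)^C\,[1+\eps(n-j)].
\end{equation}

\subsection{Response to a force}

If a force $F_n$ acts for a time $\tau_n$, the Girsanov formula for $B$ alone gives a relative entropy of order $N_n$. This diverges with $n$. The next lemma replaces it by a constant.

\begin{lemma}\label{L3}
Add the drift $s\phi$ during a window $I$. The joint law of the path and of the pieces not contained in $I$ is then multiplied by $\exp(sM-s^2\mathcal Q/2)$, where $\E M=0$. For each $p\ge2$ and $\eps\le\eps(p)$,
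\[
\|\mathcal Q\|_{L^p}+\|M\|_{L^p}^2\le C(1+b)^C\,[\phi]_n^2\qquad\text{under }\mathbb P_n^f .
\]
\end{lemma}

\begin{proof}
\emph{The density.} Condition on the past of $I$ and on the pieces not contained in $I$. Let $\mathcal H$ be the Cameron--Martin space of the remaining pieces, and let $\mathcal A:\mathcal H\to L^2(I)$ be evaluation along the path.

For a fixed velocity, the path has density $\exp(\frac12\int V\cdot dX-\frac14\int|V|^2dt)$ relative to Brownian motion, where $V$ is the drift along the path. The average over the remaining pieces is a Gaussian integral, as in linear filtering \cite{LS}. Its logarithm is quadratic in $s$. Dividing by the value at $s=0$ gives the stated form, with
\begin{equation}\label{Q}
\mathcal Q=\mathcal Q(\gamma)=\langle\gamma,(2+\mathcal A\mathcal A^*)^{-1}\gamma\rangle
=\inf_{h\in\mathcal H}\Big\{\|h\|_{\mathcal H}^2+\frac12\int_I|\gamma-\mathcal Ah|^2dt\Big\}
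\end{equation}
and $\gamma(t)=\phi(t,X_t)$. As a function of the final time, the ratio is a martingale for every $s$. So $M$ is a continuous local martingale with bracket $\mathcal Q$, and it suffices to bound $\mathcal Q$.

Note that $\mathcal Q^{1/2}$ is a seminorm in $\gamma$, and that $h$ may depend on the whole path. For $n\le1$ take $h=0$. Assume now $n\ge2$.

\emph{The cost of tent functions.} Let $T_{j,t_0}(t)=(1-|t-t_0|/\tau_j)_+$, where $t_0\in\tau_j\mathbb Z$ is interior to $I$ and $0\le j\le n-2$. Let $\rho_{j,t_0}$ be one plus the diameter of the path on the support of this tent, in units of $r_j$. We claim that for any vectors $c_{j,t_0}$,
\begin{equation}\label{tent}
\mathcal Q\Big(\sum c_{j,t_0}T_{j,t_0}\Big)\le C\sum\frac{|c_{j,t_0}|^2\rho_{j,t_0}^C}{\eps F_j^2}.
\end{equation}

Consider the pieces which are born in the first half of $[t_0-\tau_j,t_0]$ and die in the first half of $[t_0,t_0+\tau_j]$, together with those which use the two second halves. They fill a set of area $\tau_j^2/2$ in the $(s,\sigma)$ plane and have lifetimes between $\tau_j/2$ and $3\tau_j/2$. These sets are disjoint for different $(j,t_0)$. Shifting all these pieces by $2\tau_j^{-2}\Psi(x)$ shifts the velocity by exactly $T_{j,t_0}(t)\Psi(x)$.

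Choose $\psi\in C_c^\infty$ equal to $1$ on the unit ball, with vanishing moments up to order $N=d+5$. For one term of \eqref{tent} put $R=\rho_{j,t_0}r_j$ and
\[
\Psi(x)=\nabla\big[c\cdot(x-X_{t_0})\,\psi((x-X_{t_0})/R)\big].
\]
This field is longitudinal and equals $c$ along the path on the support of the tent. Its Fourier transform obeys $|\hat\Psi(k)|\le C|c|R^d\min\{(R|k|)^N,(R|k|)^{-N}\}$.

Split $\Psi$ into the shells $r_{i+1}^{-1}<|k|\le r_i^{-1}$, $i\ge0$. For $i\ge j$ use the shift just described. For $i<j$ first write the tent as a combination of $O(\tau_j/\tau_i)$ tents of mesh $\tau_i$. In the shell, the pieces used have spectral density $\asymp\eps F_i^2r_i^d\tau_i^{-2}$, because $a>0$. So the squared Cameron--Martin norm of the $i$th part is at most
\[
C\,4^{2|i-j|}\,\frac{r_i^{-2d}\sup_{\rm shell}|\hat\Psi|^2}{\eps F_i^2}
\le C\,4^{-|i-j|}\,\frac{|c|^2\rho_{j,t_0}^C}{\eps F_j^2}.
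\]
Here we used $r_i^{-d}\sup_{\rm shell}|\hat\Psi|\le C|c|\rho_{j,t_0}^{N+d}\,4^{-2.25|i-j|}$ and $F_j^2/F_i^2\le4^{1.1|i-j|}$. The part with $|k|>1$ is $O(|c|r_j^{-5})$. We leave it in the second term of \eqref{Q}, where it obeys the same bound with $i=-1$.

Different shells are orthogonal, and tents of the same mesh overlap at most twice. The Cauchy--Schwarz inequality in $j$ with weights $2^{-|i-j|}$ now gives \eqref{tent}.

\emph{Sharing the force among scales.} For $0\le m\le n-2$ let $\gamma_m$ interpolate $\gamma$ linearly on the mesh $\tau_m$, with the value zero at the ends of $I$. Put $\gamma_{-1}=\gamma$, $\gamma_{n-1}=0$ and $\delta_m=\gamma_m-\gamma_{m+1}$. Then $\gamma=\sum_{m=-1}^{n-2}\delta_m$.

The function $\delta_m$ is piecewise linear on every mesh $\tau_j$ with $0\le j\le m$. Assign to that mesh the fraction $w_j$ of $\delta_m$, and to the second term of \eqref{Q} the fraction $w_{-1}$, where
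\[
w_j=\frac{\eps N_j}{\mathcal N_m},\qquad w_{-1}=\frac1{\mathcal N_m},\qquad \mathcal N_m=1+\eps\sum_{j=0}^mN_j\asymp N_m .
\]
The last relation uses $\kappa>0$. Comparing sums over nodes with integrals, \eqref{tent} gives
\[
\mathcal Q(\delta_m)\le\frac C{N_m}\sum_{j=-1}^mw_j\int_I|\delta_m|^2\rho_j^C\,dt .
\]
The weights decay like $e^{-c\eps(m-j)}$. So \eqref{rho} implies $\sum_jw_j\tn{\rho_j^C}_{2p}\le C(1+b)^C(1+n-m)^C$.

On an interior cell of level $m+1$, with $m<n-2$, $|\delta_m|$ is bounded by the oscillation of $\gamma$. This is at most
\[
C[\phi]_nF_n\big(1+\sup_I|X|/r_n\big)\,\rho_{m+1}\,4^{-(n-m)/4}.
\]
The other cells fill a fraction $O(4^{-(n-m)})$ of $I$, and there $|\delta_m|\le2\sup|\gamma|$. Therefore
\[
\tn{\delta_m}_{4p}\le C(1+b)^C[\phi]_nF_n4^{-(n-m)/4p}.
\]
H\"older's inequality yields
\[
\|\mathcal Q\|_{L^p}^{1/2}\le C(1+b)^C[\phi]_n\sum_{m\le n-2}\Big(\frac{N_n}{N_m}\Big)^{1/2}(1+n-m)^C\,4^{-(n-m)/4p}.
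\]
Since $N_n/N_m\le4^{C\eps(n-m)}$, the sum is bounded for small $\eps$.
\end{proof}

We use two consequences.

(a) By Pinsker's inequality, adding $\phi$ during $I$ changes the joint law in lemma \ref{L3} by at most $C(1+b)^C[\phi]_n$ in total variation. This law includes all pieces alive at the end of $I$.

(b) Let the forces $\phi_i$ be supported in windows and bounded in both norms. The mean of an observable $O$ of polynomial growth is four times differentiable in their amplitudes. Each derivative equals $\E(OW)$, where $W$ is a polynomial in the corresponding martingales and brackets. Its $L^2$ norm is at most $C(1+b)^C$ times the product of the $[\phi_i]_n$, one factor for each derivative. At nonzero amplitudes, apply the lemma with the added force included in $f$.

\subsection{Loss of memory and running coefficients}

A \emph{memory} of level $n\ge0$ is a force $\omega$ which vanishes for $t\ge\tau_n$. For $n<0$ the only memory is $0$. Under $\mathbb P_n^\omega$, the force obtained by restarting at level $n$ is again a memory, and it evolves as a Markov process. Let $\Pi_n$ be its transition kernel over the time $2\tau_n$. After time $\tau_n$ the initial memory has died, so lemmas \ref{L1} and \ref{L2} give
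\begin{equation}\label{lyap}
\int\|\omega'\|_n^p\,\Pi_n(\omega,d\omega')\le C\eps^{p/2}\ln^p(e+\|\omega\|_n).
\end{equation}
The same bound holds after one cell.

\begin{lemma}\label{L4}
If $\|\omega\|_n,\|\tilde\omega\|_n\le1$, then $\Pi_n(\omega,\cdot)$ and $\Pi_n(\tilde\omega,\cdot)$ differ by at most $\eps^{1/4}$ in total variation. There is a unique invariant law $\pi_n$. For fixed $p$ and small $\eps$, every function with $|U(\omega)|\le1+\|\omega\|_n^p$ satisfies
\begin{equation}\label{mix}
|\Pi_n^kU(\omega)-\pi_n(U)|\le C(2/3)^k(1+\|\omega\|_n^p).
\end{equation}
\end{lemma}

\begin{proof}
The first claim is trivial for $n<0$. Assume it at level $n-1$, and restart at time $\tau_n$ at level $n-1$. The force consists of a memory $\omega'$ of level $n-1$ and of the pieces of level $n$. By lemma \ref{L1}, the norm of the former and the regular norm of the latter are $O(\sqrt\eps)$ in every $L^p$.

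By (a), switching off the action of the level-$n$ pieces during $[\tau_n,2\tau_n]$ costs $C\sqrt\eps$ in total variation. After this change the memory of level $n-1$ evolves by $\Pi_{n-1}^2$. The level-$n$ pieces alive at $2\tau_n$ were born after $\tau_n$, so they are now independent of the path. By homogeneity they add to the final memory an independent field of a fixed law.

It remains to compare the laws $\Pi_{n-1}^2(\omega',\cdot)$ for the two initial conditions. There are two attempts at coupling. Each fails with probability at most $\eps^{1/4}$, unless a memory has norm above $1$. By \eqref{lyap}, that has probability $O(\eps)$. The total distance is thus at most $C\sqrt\eps\le\eps^{1/4}$.

For the rest we use the form of Harris' argument given in \cite{HM}. Take the distance $\mathbf 1_{\omega\ne\tilde\omega}(1+\|\omega\|_n^p+\|\tilde\omega\|_n^p)$. If both norms are at most $1$, the first claim and \eqref{lyap} contract its mean by a factor $2/3$. Otherwise the distance is at least $2$, and \eqref{lyap} alone does so. This gives $\pi_n$ and \eqref{mix}.
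\end{proof}

By uniqueness, $\pi_n$ is isotropic and invariant over a single cell. By \eqref{lyap}, $\|\omega\|_n=O(\sqrt\eps)$ under $\pi_n$ in every $L^p$.

Consider the stationary field $v_0+\dots+v_{n-1}+\sqrt\zeta\,v_n$ with $0\le\zeta\le1$. We introduce three kinds of \emph{insertion} at an integer time $k$:
\begin{itemize}
\item $\Delta_k$ is the increment of $X/r_n$ over the $k$th cell.
\item $\partial_k$ is the gradient at $c=0$ when the force $cF_nT_{n,k\tau_n}(t)$ is added.
\item $\mathcal D_k$ is the second derivative at $s=0$ when the force $sU_k$ is added. Here $U_k$ is an independent copy of the pieces of level $n$ born in the $k$th cell, divided by $\sqrt\eps$.
\end{itemize}
Brackets denote expectations, with the derivatives acting on them.

\begin{lemma}\label{L5}
The quantities
\[
\langle\Delta_k\cdot\Delta_l\rangle,\quad\langle\partial_k\cdot\Delta_l\rangle,\quad
\langle\mathcal D_i\,\Delta_k\cdot\Delta_l\rangle,\quad\langle\mathcal D_i\,\partial_k\cdot\Delta_l\rangle
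\]
decay exponentially in the diameter of the set of indices, uniformly in $n$, $\eps$ and $\zeta$. Under a common shift of the indices to infinity they converge to their stationary values $\langle\cdots\rangle_\pi$.
\end{lemma}

\begin{proof}
By (b), any group of these insertions has conditional mean at most $C(1+\|\omega\|_n)^C$, given an earlier memory $\omega$. So \eqref{mix} gives the convergence.

Split the insertions at the largest gap, and represent the derivatives in the earlier group by (b). By \eqref{mix}, the mean equals the mean of the earlier group times the stationary mean of the later one, up to an error exponentially small in the gap.

This product vanishes. A group without increments has mean zero. A group with an odd total number of $\Delta$ and $\partial$ has stationary mean zero by reflection symmetry. In each of the four quantities, every splitting has an earlier or later group of the first kind, or a later group of the second.
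\end{proof}

Hence the limits $D=\lim\E|X_T|^2/2dT$ and $\mu=\lim\chi(T)/T$ exist for the truncated field, along $T\in\tau_n\mathbb N$. For $\zeta=1$ we call them $D_n,\mu_n$. For $\zeta=0$ they are $D_{n-1},\mu_{n-1}$, and $D_{-1}=\mu_{-1}=1$. The tents sum to one, so the dimensionless running coefficients are
\begin{equation}\label{GK}
\bar D_n=\frac{D_n\tau_n}{r_n^2}=\frac1{2d}\sum_l\langle\Delta_0\cdot\Delta_l\rangle_\pi,\qquad
\bar\mu_n=\frac{\mu_nF_n\tau_n}{r_n}=\frac1d\sum_l\langle\partial_0\cdot\Delta_l\rangle_\pi .
\end{equation}
Increasing $\zeta$ is the same in law as adding an independent Gaussian field. Thus $\partial_\zeta=\frac\eps2\sum_i\mathcal D_i$ at finite $T$. Letting $T\to\infty$ with lemma \ref{L5} gives the exact relations
\begin{align}
(D_n-D_{n-1})\frac{\tau_n}{r_n^2}&=\frac\eps{4d}\int_0^1\!d\zeta\sum_{k,l}\langle\mathcal D_0\,\Delta_k\cdot\Delta_l\rangle_\pi,\label{exD}\\
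(\mu_n-\mu_{n-1})\frac{F_n\tau_n}{r_n}&=\frac\eps{2d}\int_0^1\!d\zeta\sum_{k,l}\langle\mathcal D_0\,\partial_k\cdot\Delta_l\rangle_\pi .\label{exM}
\end{align}

\subsection{The effective diffusion and the RG functions}

\begin{lemma}\label{L6}
Let $\eps\to0$ along a sequence, with arbitrary levels $n=n(\eps)\ge0$, and let $(\bar D_n,\bar\mu_n)\to(\bar D,\bar\mu)$. Suppose that $\|f\|_n$ is bounded and $F_n^{-1}f(\tau_nt,r_nx)\to\bar f(t,x)$ locally uniformly for $t>0$. Then under $\mathbb P_n^f$ the paths $X_{\tau_nt}/r_n$ are tight and have bounded moments. Every limit solves
\begin{equation}\label{limit}
dY_t=\bar\mu\,\bar f(t,Y_t)\,dt+\sqrt{2\bar D}\,dB_t .
\end{equation}
\end{lemma}

\begin{proof}
Tightness follows from \eqref{cell} and Kolmogorov's criterion. Below, $j=n-m$ and $h=4^{-m}$. We let $\eps\to0$ first and $m\to\infty$ afterwards.

\emph{Constant forces.} Let the force be $cF_n+f_0$ with $\|f_0\|_n\to0$. Restart at time $\tau_j$ at level $j$. By lemma \ref{L1}, the new force is the sum of $cF_n$, a memory of norm $o(1)$, and a force of regular norm $o(1)$.

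By (a), removing the last part over the whole time interval considered costs $o(1)$. Removing $cF_n$ during the next two cells costs $O(|c|h^{1/2})$. By lemma \ref{L4}, the memory at the end of these two cells then has the law $\Pi_j(0,\cdot)$ up to $o(1)$. The displacement before time $3\tau_j$ is negligible as $m\to\infty$. So the limit law does not depend on $f_0$.

By (a) it is continuous in $c$, and we can choose one subsequence along which it exists for all $c$. Restarting at level $n$ at any time again gives a force $cF_n+o(1)$. The limit is therefore continuous with independent stationary increments. It is a Brownian motion with some drift $\beta(c)$. For $c=0$ it is isotropic, with covariance $2D't$.

The same limit is obtained from $\mathbb P_j$ with force $cF_n+o(1)$. Indeed, the argument also applies at level $j$, and conditioning on the levels in $(j,n]$ produces such a force. Apply (b) at level $j$, where the force has norm $O(|c|h^{1/2})$ and the rescaled unit of length is $h^{1/2}$. It shows that $h\beta(c)$ is linear in $c$ up to $O(h^{3/2})$. Letting $h\to0$ and using isotropy, we get $\beta(c)=\mu'c$.

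\emph{General forces.} Restart at level $j$ at a rescaled point $(t,x)$ in a compact subset of $\{t>0\}$. Up to a force of norm $o(1)$, the new force is the translate of $f$. It has norm $O(h^{1/2})$, and it differs from the constant $\bar f(t,x)F_n$ by $O(h^{3/4})$ in $[\,\cdot\,]_j$.

By (b) and the preceding step, the rescaled increment over one cell has, as $\eps\to0$, conditional mean $\mu'\bar fh+O(h^{5/4})$ and second moment matrix $2D'h\,\mathbf 1+O(h^{3/2})$. By lemma \ref{L2} its third absolute moment is $O(h^{3/2})$. Taylor's formula shows that every limit solves the martingale problem for \eqref{limit} with the coefficients $D',\mu'$.

\emph{Identification.} Apply this to the terms of \eqref{GK}. The initial memory is $o(1)$. Derivatives converge because the higher derivatives are bounded by (b), and the sums are dominated by lemma \ref{L5}. For the limiting Brownian motion the two sums equal $D'$ and $\mu'$. Hence $D'=\bar D$ and $\mu'=\bar\mu$.
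\end{proof}

Define
\[
q=\frac{\bar D}{u+\bar D},\qquad y=\frac{g\bar\mu^2}{d\,\bar D(u+\bar D)} .
\]

\begin{lemma}\label{L7}
Assume \textup{(H$_j$)} for $j\le n$, and let $(\bar D_n,\bar\mu_n)$ lie in a fixed compact subset of $(0,\infty)^2$. Then, with $q,y$ taken at level $n$,
\begin{align}
\ln(\bar D_{n+1}/\bar D_n)&=\eps\ln2\,\big[\,y(1-2aq)-\xi+o(1)\big],\label{recD}\\
\ln(\bar\mu_{n+1}/\bar\mu_n)&=\eps\ln2\,\big[\,1-\xi-aqy+o(1)\big].\label{recM}
\end{align}
The errors are bounded for all $n\ge-1$, and tend to zero uniformly as $\eps\to0$ and $n\to\infty$.
\end{lemma}

\begin{proof}
Use \eqref{exD} and \eqref{exM} at level $n+1$. Boundedness follows from lemma \ref{L5}.

Take a sequence with $\eps\to0$, $n\to\infty$ and $(\bar D_n,\bar\mu_n)\to(\bar D,\bar\mu)$. At level $n$, the initial memory and $\sqrt\zeta\,v_{n+1}$ are forces of norm $o(1)$. In the units of level $n$, the field $v_{n+1}/\sqrt\eps$ converges in law to a Gaussian field. Its covariance is \eqref{cov} without the cutoff, with $\eps g|k|^{-2\eps}$ replaced by $g$ and the time factor by
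\[
G(k,t)=\int_1^4u^2k^4e^{-uk^2\sigma}(\sigma-|t|)_+\,d\sigma .
\]
For the forces defining the insertions, \eqref{limit} has a unique solution. By lemmas \ref{L5} and \ref{L6} and (b), the sums in \eqref{exD} and \eqref{exM} converge to the same sums for \eqref{limit}. These are the lowest-order corrections for a Brownian motion $Y^0$ of diffusivity $\bar D$ in a weak field $V$, equal to $\sqrt\eps\bar\mu$ times the limiting field.

To second order in $V$,
\[
Y_T=Y^0_T+\int_0^TV(t,Y^0_t)\,dt+\iint_{0<s<t<T}\big(V(s,Y^0_s)\cdot\nabla\big)V(t,Y^0_t)\,ds\,dt .
\]
The tensor in \eqref{cov} has trace $1$ and longitudinal part $a$. Take the mean square of $Y_T$, and then its mean when $Y^0$ has a small drift. Per unit time this gives
\begin{align*}
\delta\bar D&=\frac{\eps g\bar\mu^2}{d}\int_0^\infty\!k\,dk\int_0^\infty\!dt\;G(k,t)\,(1-2a\bar Dk^2t)\,e^{-\bar Dk^2t},\\
\frac{\delta\bar\mu}{\bar\mu}&=-\frac{\eps g\bar\mu^2}{d}\int_0^\infty\!k\,dk\int_0^\infty\!dt\;G(k,t)\,ak^2t\,e^{-\bar Dk^2t}.
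\end{align*}
In the variables $k^2t$ and $k^2\sigma$, P\'olya's formula yields
\[
\int_0^\infty k\,dk\int_0^\infty dt\;G(k,t)\,\Phi(k^2t)=\ln2\int_0^\infty e^{-ut}\Phi(t)\,dt .
\]
Thus $\delta\bar D/\bar D=\eps\ln2\;y(1-2aq)$ and $\delta\bar\mu/\bar\mu=-\eps\ln2\;aqy$. Finally, passing to the units of level $n+1$ multiplies $\bar D$ by $4^{-\eta/z}$ and $\bar\mu$ by $4^{(\eps-\eta)/z}$. This gives the remaining terms.
\end{proof}

The main terms are the one-loop RG functions of \cite{Ant00}. The point of lemma \ref{L7} is that $\bar D_n,\bar\mu_n$ are exact quantities and that the remainder is controlled at all scales.

\section{Fixed points and scaling regimes}

In the variable $l=\eps n\ln2$, the recursion approximates the flow
\begin{equation}\label{flow}
(\ln\bar D)'=y(1-2aq)-\xi,\qquad(\ln\bar\mu)'=1-\xi-aqy .
\end{equation}
A fixed point must have $y_*=\kappa$ and $q_*=(1-\xi)/a\kappa$. The condition $0<q_*<1$ is exactly \eqref{sector}, and then
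\[
\bar D_*=\frac{uq_*}{1-q_*},\qquad \bar\mu_*^2=\frac{d\kappa}{g}\,\bar D_*(u+\bar D_*).
\]
The ratio $u/\bar D_*=a(2\eps-\eta)/(\eps-\eta)-1$ is the coordinate $u_*$ of FPV in \cite{Ant00,HJJR}.

This point attracts the whole quadrant. Put $c_0=1-2aq$, $e_1=y-\kappa$ and $e_2=2a\kappa(q-q_*)$. Then \eqref{flow} becomes
\[
(\ln\bar D)'=c_0e_1-e_2,\qquad(\ln y)'=-e_1-q(c_0e_1-e_2).
\]
The function
\[
\mathcal V=y-\kappa\ln y+2a\kappa\big[\ln(u+\bar D)-q_*\ln\bar D\big]
\]
has compact sublevel sets in $(0,\infty)^2$, and
\begin{equation}\label{Vdot}
\mathcal V'=-(1+qc_0)e_1^2+(q+c_0)e_1e_2-e_2^2 .
\end{equation}
The discriminant is $(q-c_0)^2-4$. It is negative because $-1<q-c_0<2$. So $\mathcal V'<0$ away from the fixed point.

\begin{theorem}
Let $d\ge1$, $0<a\le1$ and $g,u>0$, and let the ratio $\xi=\eta/\eps$ satisfy \eqref{sector}. There is $\eps_0>0$ such that for $0<\eps<\eps_0$, all $t\ge1$ and all $p\ge2$,
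\begin{gather}
C_p^{-1}\,t^{p/(2-\eta)}\le\E|X_t|^p\le C_p\,t^{p/(2-\eta)},\label{main}\\
C^{-1}\,t^{(2-\eps)/(2-\eta)}\le\chi(t)\le C\,t^{(2-\eps)/(2-\eta)}.\label{main2}
\end{gather}
The constants do not depend on $\eps$. They and $\eps_0$ can be chosen locally uniformly in $(a,\xi,g,u)$. Moreover,
\begin{equation}\label{amp}
\lim_{\eps\to0}\limsup_{t\to\infty}\bigg(\Big|\frac{\E|X_t|^2}{2d\,t^{2/(2-\eta)}}-\bar D_*\Big|+\Big|\frac{\chi(t)}{t^{(2-\eps)/(2-\eta)}}-\bar\mu_*\Big|\bigg)=0 .
\end{equation}
In the same double limit, the law of $t^{-1/(2-\eta)}X_t$ tends to the centred Gaussian law with covariance $2\bar D_*\mathbf 1$.
\end{theorem}

\begin{proof}
Let $\mathcal V_0$ be the value of $\mathcal V$ at $(\bar D_{-1},\bar\mu_{-1})=(1,1)$, and let $\mathcal K=\{\mathcal V\le\mathcal V_0+1\}$. This compact set does not depend on $A$.

\emph{Choice of $A$.} A limit of forces with $\|f\|_n\to b$ obeys $|\bar f|\le bt^{-1/2}\ln(e+1/t+t+|x|)$ for $t\le1$. If $(\bar D,\bar\mu)\in\mathcal K$, then for any solution of \eqref{limit} the quantity $S=\sup_{t\le1}|Y_t|$ satisfies
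\[
S\le C\big[\sup_{t\le1}|B_t|+b\ln(e+S)\big].
\]
Hence $\E S\le C_{\mathcal K}(1+b)^2$. Fix $A>\max(A_0,C_{\mathcal K})$.

For small $\eps$, the statements (H$_j$), $j<n$, together with $(\bar D_n,\bar\mu_n)\in\mathcal K$ imply (H$_n$). Otherwise there would be counterexamples with $\eps\to0$. By lemma \ref{L2} their forces have norm at most $b_1$. By the Arzel\`a--Ascoli theorem, a subsequence satisfies the assumptions of lemma \ref{L6}. Then $\E R_n\to\E S$ along a further subsequence, which contradicts the choice of $A$.

\emph{The induction.} Suppose that (H$_j$) and $(\bar D_j,\bar\mu_j)\in\mathcal K$ hold for $j\le n$. By lemma \ref{L7}, each step changes $\mathcal V$ by $O(\eps)$. By \eqref{Vdot}, there is $n_0$ such that, for $n\ge n_0$ and small $\eps$, the step decreases $\mathcal V$ whenever $\mathcal V\ge\mathcal V_0+\frac12$. The first $n_0$ steps change $\mathcal V$ by $O(n_0\eps)$. So $(\bar D_{n+1},\bar\mu_{n+1})\in\mathcal K$ for small $\eps$, and (H$_{n+1}$) follows. Both statements therefore hold for all $n$.

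Outside any given neighbourhood of the fixed point, the late steps decrease $\mathcal V$ by at least a fixed multiple of $\eps$, once $\eps$ is small enough. Consequently
\begin{equation}\label{conv}
\lim_{\eps\to0}\limsup_{n\to\infty}\big(|\bar D_n-\bar D_*|+|\bar\mu_n-\bar\mu_*|\big)=0 .
\end{equation}

\emph{The full field.} Write $t=s\tau_n$ with $1\le s<4$. By \eqref{full}, the tracer in the field $v$ has the law $\mathbb P_n^f$ with a force of norm $O(\sqrt\eps)$. By lemma \ref{L6}, as $\eps\to0$ the law of $X_t/r_n$ approaches the Gaussian law with covariance $2\bar D_ns\mathbf 1$, uniformly in $n$ and $s$. Its moments are bounded by \eqref{cell}.

Applying lemma \ref{L6} and (b) with an added constant force gives $\chi(t)=(r_n/F_n)(\bar\mu_ns+o(1))$, again uniformly. We have $r_n=\tau_n^{1/z}$, $r_n/F_n=\tau_n^{(2-\eps)/z}$ and $(\bar D_n,\bar\mu_n)\in\mathcal K$. This proves \eqref{main} and \eqref{main2}, and \eqref{conv} gives the remaining limits. For local uniformity, let the parameters converge along the sequences used above.
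\end{proof}

The theorem says that the diffusivity at length $r$ is of order $r^{\eta}$ and the mobility of order $r^{\eta-\eps}$. These are the relations $\gamma_1^*=\eta$ and $\gamma_2^*=\eta-\eps$, now for the actual process. The sector contains subdiffusive rays, with $\eta<0$, precisely when $\alpha>d-1$. Since $\eps_0$ is locally uniform in $\xi$, a gap of the kind reported in \cite{Men} cannot occupy any open angle of \eqref{sector} at the origin.

The sector is sharp in the following sense. For $\xi<2$ outside it, \eqref{flow} has no fixed point. The ratio $\bar N=\bar D/\bar\mu^2$ obeys
\[
\bar N'=\frac{g}{d(u+\bar D)}-\kappa\bar N .
\]
If $\bar D$ stayed in a compact subset of $(0,\infty)$, the orbit would be precompact, and the Poincar\'e--Bendixson theorem would supply a fixed point. So $\bar D$ leaves every such subset. The induction can be run along any finite part of the orbit, with $\mathcal K$ a compact neighbourhood of that part. Hence \eqref{main} cannot hold with constants independent of $\eps$.

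\section{Conclusions}

The regime with finite correlation time, left open in the two-loop analysis \cite{HJJR} and later studied only in perturbation theory, exists on every ray of the sector \eqref{sector} for small $\eps$. Its exponents are exactly those required by the RG equations. They hold in every dimension and for any nonzero compressibility, and they do not depend on the bare parameters $g$ and $u$. The proof uses no expansion beyond the first order, because the remainder is bounded uniformly in the scale and the fixed point is attracting.

The result has limits. The threshold $\eps_0$ is not explicit, and the Kolmogorov values $\eps=\eta=4/3$ are out of reach. The amplitudes are determined only up to errors which vanish with $\eps$. The frozen and rapid-change regimes, the boundaries of the sector, and the anomalous scaling of the structure functions are not treated.

\end{document}
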